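\documentclass[a4paper,10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{constr}[subsection]{Construction}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{exam}[subsection]{Example}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\sA}{\mathcal A}\nc{\sB}{\mathcal B}\nc{\sC}{\mathcal C}\nc{\sD}{\mathcal D}
\nc{\sE}{\mathcal E}\nc{\sF}{\mathcal F}\nc{\sG}{\mathcal G}\nc{\sI}{\mathcal I}
\nc{\sP}{\mathcal P}\nc{\sS}{\mathcal S}\nc{\sT}{\mathcal T}\nc{\sU}{\mathcal U}
\nc{\sX}{\mathcal X}
\nc{\bS}{\mathbf S}\nc{\bT}{\mathbf T}\nc{\Z}{\mathbf Z}\nc{\N}{\mathbf N}
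\nc{\Q}{\mathbf Q}\nc{\un}{\mathbf 1}
\nc{\K}{\on{K}}\nc{\THH}{\on{THH}}\nc{\HH}{\on{HH}}\nc{\TC}{\on{TC}}\nc{\TR}{\on{TR}}
\nc{\Fun}{\on{Fun}}\nc{\End}{\on{End}}\nc{\map}{\on{map}}\nc{\Map}{\on{Map}}
\nc{\Cone}{\on{Cone}}\nc{\Cyl}{\on{Cyl}}\nc{\Fib}{\on{Fib}}\nc{\Cofib}{\on{Cofib}}
\nc{\Idem}{\on{Idem}}\nc{\BGL}{\on{BGL}}
\nc{\Cat}{\mathrm{Cat}}\nc{\Alg}{\mathrm{Alg}}\nc{\Mod}{\mathrm{Mod}}
\nc{\Proj}{\mathrm{Proj}}\nc{\Perf}{\mathrm{Perf}}\nc{\Spt}{\mathrm{Spt}}
\nc{\Cyc}{\mathrm{Cyc}}\nc{\Mot}{\mathcal M_{\mathrm{loc}}}
\nc{\padd}{\Cat^{\mathrm{padd}}_\infty}\nc{\perf}{\Cat^{\mathrm{perf}}_\infty}
\nc{\fin}{\mathrm{fin}}\nc{\cn}{\mathrm{cn}}\nc{\id}{\mathrm{id}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Rings up to Hochschild homology are cyclotomic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that inverting the Hochschild homology isomorphisms in the ordinary category of rings produces the $\infty$-category of pointed connective cyclotomic $\THH(\Z)$-modules. We deduce that topological cyclic homology is the derived functor of the set of idempotents. We also show that every $\K(\Z)$-linear map from a connective module to $\TC$ of a connective cyclotomic $\THH(\Z)$-module is the cyclotomic trace of an ordinary ring.
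\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{}
Kan and Thurston showed that every connected space has the homology of a discrete group \cite{KT}. So a piece of elementary algebra, seen through a homology theory, can contain a whole homotopy theory. Ramzi, Sosnilo and Winges found results of this kind in algebraic K-theory: all spectra occur as K-theory spectra of stable $\infty$-categories \cite{RSW24}, and localizing motives are obtained from stable $\infty$-categories by inverting a class of functors \cite{RSW25}. Their models are homotopical objects from the start. In this paper we determine the homotopy theory contained in \emph{ordinary rings}, seen through Hochschild homology.

Let $k$ be a commutative ring and $\Alg_k^\heartsuit$ the ordinary category of associative unital $k$-algebras. Let $W$ be the class of homomorphisms inducing an isomorphism on derived Hochschild homology $\HH_*(-/k)$. For flat algebras, and so for all algebras over a field, this is the homology of the classical Hochschild complex. On the other side, let $\Cyc^{\cn}_{k,*}$ be the $\infty$-category of connective $\THH(k)$-modules $X$ in cyclotomic spectra, equipped with a module map $\THH(k)\to X$.

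\begin{thmX}[Theorem~\ref{thm:main}]\label{thmX:main}
Topological Hochschild homology induces an equivalence of $\infty$-categories
\[
\Alg_k^\heartsuit[W^{-1}]\simeq \Cyc^{\cn}_{k,*}.
\]
The same holds for flat $k$-algebras, and for connective $\mathbf E_1$-algebras over any connective $\mathbf E_\infty$-ring $k$.
\end{thmX}

In particular, every connective cyclotomic $\THH(\Z)$-module is $\THH(R)$ for a torsion-free ring $R$, and every connective cyclotomic spectrum is $\THH$ of a connective ring spectrum. The left-hand side of the equivalence involves no spectra, no circle action and no Frobenius. These are all recovered from the class $W$, and any invariant of rings which inverts $W$ is a functor of them.

Among rings one cannot desuspend, there are no free algebras on generators of negative degree, and homotopy colimits are rarely discrete. Thus the constructions of \cite{RSW24,RSW25} are not available. We replace them with the following:
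\begin{enumerate}
\item a criterion which recognizes $\THH$ using only free algebras on generators of degree zero (Theorem~\ref{thm:recognition});
\item cones and weak cylinders of additive categories which preserve discreteness (Lemmas~\ref{lem:flat} and~\ref{lem:resolution});
\item a representation of higher K-theory classes by additive functors (Proposition~\ref{prop:classes});
\item a passage from diagrams of categories to diagrams of unital rings (Lemma~\ref{lem:rings}).
\end{enumerate}

\subsection{}
Topological cyclic homology was constructed by B\"okstedt, Hsiang and Madsen using equivariant stable homotopy theory \cite{BHM}, and later by Nikolaus and Scholze using the Tate diagonal \cite{NS}. Theorem~\ref{thmX:main} gives a definition which needs neither. The mapping spaces in $\Alg_k^\heartsuit[W^{-1}]$ satisfy
\[
\Map(k\times k,R)\simeq\Omega^\infty\TC(R),\qquad \Map(k[x],R)\simeq\Omega^\infty\TR(R).
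\]
Before localization these are the set $\Idem(R)$ of idempotents and the underlying set of $R$.

\begin{thmX}[Theorem~\ref{thm:universal}]
Each of the natural transformations
\[
\Idem(R)\to\Omega^\infty\TC(R),\qquad R\to\Omega^\infty\TR(R),\qquad \Omega^\infty\K(R)\xrightarrow{\mathrm{tr}}\Omega^\infty\TC(R)
\]
on $\Alg_k^\heartsuit$ is initial among transformations from its source to a space-valued functor which inverts $W$.
\end{thmX}

The same method shows that, over a regular base, K-theory and $\THH$ can be prescribed independently, together with the trace.

\begin{thmX}[Theorem~\ref{thm:trace}]
Let $k$ be a regular noetherian commutative ring, $X$ a connective cyclotomic $\THH(k)$-module, $M$ a connective $\K(k)$-module, and $f:M\to\TC(X)$ a $\K(k)$-linear map. There is a flat $k$-algebra $R$ with $\K(R)\simeq M$ and $\THH(R)\simeq X$ whose cyclotomic trace is $f$.
\end{thmX}

The rings we construct are large and noncommutative, and they depend on choices. Noncommutativity is essential: a map of commutative rings lies in $W$ only if it is an isomorphism.

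\subsection{Earlier work}
Using the Dundas--McCarthy theorem for a realization problem is the idea of \cite{RSW24}, and treating fully faithful functors as cofibrations is the idea of \cite{RSW25}. Levy, Liang and Sosnilo ask whether additive $\infty$-categories also form a category of cofibrant objects \cite{LLS}. We do not answer this, and work with a weaker factorization property instead. Ramzi computed the operations on $\THH$ of stable $\infty$-categories by means of free algebras on generators of negative degree \cite{Ram25}, and we use his result. The small object argument in Section~\ref{sec:realization} is close to the one in \cite{Ram26}, where K-theory classes of rigid tensor categories are created and killed relative to the dimension map.

The tower in Proposition~\ref{prop:tower} is a version of the one of Lindenstrauss and McCarthy \cite{LM}; see also \cite{KMN}. The affine line corepresents $\TR$ in cyclotomic spectra by McCandless \cite{McC}, and in localizing motives, for connective rings, by Efimov \cite{Efi}. Our cones are variants of those of Karoubi and Wagoner \cite{Wag}, and the representation of K-theory classes by homology spheres goes back to Hausmann \cite{Hau}.

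\subsection{Notation}
\begin{itemize}
\item Unless stated otherwise, $k$ is a connective $\mathbf E_\infty$-ring. Algebras are $\mathbf E_1$-algebras. We write $\bS$ for the sphere spectrum and $\bT$ for the circle group.
\item $\perf$ and $\padd$ are the $\infty$-categories of small idempotent complete stable, respectively additive, $\infty$-categories. For a connective ring spectrum $R$, the finitely generated projective modules form $\Proj_R\in\padd$.
\item $\Cyc$ is the $\infty$-category of cyclotomic spectra of \cite{NS}, and $\Cyc_k=\Mod_{\THH(k)}(\Cyc)$. We put $\TC(X)=\map_{\Cyc}(\bS,X)$. Connectivity refers to the underlying spectrum.
\item $\K$ is nonconnective K-theory and $\K^{\cn}$ is its connective cover. Mapping spectra are denoted by $\map$ and mapping spaces by $\Map$.
\item Localizations are Dwyer--Kan localizations. They are formed in a larger universe, as are classifying spaces of large $\infty$-categories.
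\end{itemize}

\section{Reminder on additive categories and their motives}

\subsection{Additive $\infty$-categories}
The $\infty$-category $\padd$ is presentable, its finite products are coproducts, and its filtered colimits are computed on underlying $\infty$-categories. It is closed symmetric monoidal, with unit $\Proj_\bS$ and internal hom $\Fun_\times$ \cite[\S4.8.1]{HA}. We say that some objects {\bf generate} $\sA\in\padd$ if they do so under finite sums and retracts. A colimit is generated by the images of the terms of the diagram.

Put $\hat\sA=\Fun_\times(\sA^{\mathrm{op}},\Spt)$ and let $\sA^\fin\subset\hat\sA$ consist of the compact objects. The functor $(-)^\fin:\padd\to\perf$ is a symmetric monoidal left adjoint, and $\sA$ is the heart of a bounded weight structure on $\sA^\fin$ (see \cite[\S2]{ES}). In particular, the spectra $\map(a,a')$ are connective for $a,a'\in\sA$. The objects $a\otimes b$ generate $\sA\otimes\sB$, and
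\[
\map(a\otimes b,a'\otimes b')\simeq\map(a,a')\otimes\map(b,b').
\]

Let $\Cat_k$ be the $\infty$-category of $\Proj_k$-modules in $\padd$. Its colimits are computed in $\padd$, and the mapping spectra of its objects are $k$-modules. A {\bf pointing} of $\sA\in\Cat_k$ is a map $\Proj_k\to\sA$, that is, an object of $\sA$. The functor $R\mapsto(\Proj_R,R)$ identifies connective $k$-algebras with the full subcategory of those pointed objects of $\Cat_k$ which are generated by their base point \cite[\S4.8.5]{HA}. We refer to such pointed objects simply as algebras.

\subsection{Motives}
Blumberg, Gepner and Tabuada construct a universal filtered colimit preserving localizing invariant $\sU:\perf\to\Mot$. It is symmetric monoidal, the unit $\un\in\Mot$ is compact, and $\map(\un,\sU(\sC))\simeq\K(\sC)$ \cite{BGT13,BGT14}. Topological Hochschild homology factors through a colimit-preserving symmetric monoidal functor $\THH:\Mot\to\Cyc$, whose effect on maps out of $\un$ is the cyclotomic trace (see \cite{BM} and \cite[\S1.1.2]{HN}).

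For additive $\sA$ we write $\sU(\sA)=\sU(\sA^\fin)$, and likewise for $\K$ and $\THH$. We obtain functors
\[
\Cat_k\xrightarrow{\ \sU\ }\Mod_{\sU(k)}(\Mot)\xrightarrow{\THH}\Cyc_k.
\]
A functor inverted by $\sU$ is a {\bf motivic equivalence}. Note that $\sU$ preserves filtered colimits and finite products, so that $\sU(f\oplus g)\simeq\sU(f)+\sU(g)$.

\begin{lem}\label{lem:pushout}
A pushout of a fully faithful functor in $\padd$ is fully faithful, and $\sU$ preserves such pushouts.
\end{lem}
\begin{proof}
The functor $(-)^\fin$ preserves pushouts, and it preserves and detects full faithfulness. So the first claim follows from the same claim in $\perf$ \cite[Proposition~2.8]{RSW25}. The two fully faithful functors in the square have the same Karoubi quotient, which gives the second claim.
\end{proof}

\subsection{The plus construction}\label{ssec:plus}
For $\sE\in\padd$, the map
\[
[-]:\sE^\simeq=\Map(\Proj_\bS,\sE)\xrightarrow{\ \sU\ }\Omega^\infty\K(\sE)
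\]
is a group completion. For $\sE=\Proj_R$, the maps $\BGL_r(R)\to\Omega^\infty\K(R)$, $e\mapsto[e]-[R^r]$, assemble to an acyclic map from $\BGL(R)$ to the component of zero. For rings these facts are the comparison with the plus construction \cite[Lemma~9.39]{BGT13}. The general case follows because $\sE$ is a filtered union of subcategories of the form $\Proj_R$.

\section{Recognizing topological Hochschild homology}

The goal of this section is a criterion for a map $\THH(\sA)\to X$ to be an equivalence. We first study maps out of $\THH$ of a free algebra.

\begin{defn}
For a finite spectrum $V$, let $T_V=\bigoplus_{m\ge0}(V^\vee)^{\otimes m}$ be the free algebra on the dual of $V$. The {\bf reduced part} of a functor $F$ from finite spectra to spectra is its summand $V\mapsto\Fib(F(V)\to F(0))$. For $X\in\Cyc$, let $\TR(X;V)$ be the reduced part of
\[
V\mapsto\map_{\Cyc}(\THH(T_V),X).
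\]
Restriction along $V^\vee\to T_V\to\THH(T_V)$ gives a natural map $\epsilon:\TR(X;V)\to V\otimes X$.
\end{defn}

For a connective ring spectrum $R$, the spectrum $\TR(\THH(R);\bS)$ is the usual integral $\TR(R)$ \cite{McC}.

\begin{prop}\label{prop:tower}
Let $X$ be a connective cyclotomic spectrum. Naturally in $V$, the spectrum $\TR(X;V)$ is the limit of a tower $\TR^m(X;V)$ with $\TR^0(X;V)=0$ and
\[
\Fib\big(\TR^m(X;V)\to\TR^{m-1}(X;V)\big)\simeq(V^{\otimes m}\otimes X)_{hC_m}.
\]
The projection to $\TR^1(X;V)$ is $\epsilon$.
\end{prop}
\begin{proof}
The grading of $T=T_V$ gives a decomposition $\THH(T)=\bS\oplus\bigoplus_{m\ge1}H_m$, in which the Frobenius is the sum of maps $\varphi_p:H_j\to H_{pj}^{tC_p}$ \cite[Appendix~A]{AMMN}. The weight $m$ part of the cyclic bar construction is $(\Lambda[m-1]_+\otimes(V^\vee)^{\otimes m})_{hC_m}$, where $\Lambda[m-1]$ is the standard cyclic simplex. It is $m$-skeletal, and $H_m$ is induced from $(V^\vee)^{\otimes m}$ along $C_m\subset\bT$.

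By \cite[Proposition~II.1.5]{NS}, $\TR(X;V)$ is the fiber of the map
\[
\prod_{m\ge1}\map(H_m,X)^{h\bT}\to\prod_{p}\prod_{j\ge1}\map(H_j,X^{tC_p})^{h\bT},
\qquad (f_m)\mapsto(\varphi_pf_j-f_{pj}^{tC_p}\varphi_p).
\]
Give the factor $(p,j)$ the weight $pj$. Define $\TR^m(X;V)$ by keeping the factors of weight at most $m$ on both sides. The limit of this tower is $\TR(X;V)$, and the projection to the first stage is $\epsilon$. With $L=\map(H_m,X)$, the $m$th layer is the fiber of
\[
L^{h\bT}\to\prod_{p\mid m}(L^{tC_p})^{h(\bT/C_p)}\to\prod_{p\mid m}\map(H_{m/p},X^{tC_p})^{h\bT}.
\]
Here the first map is the canonical one. The second comes from the lax monoidal structure of $(-)^{tC_p}$ and from $\varphi_p$.

We claim that the second map is an equivalence. Consider triples consisting of a spectrum $H$ with $C_p$-action, a spectrum $H'$ and a map $H'\to H^{tC_p}$. Call a triple good if the induced map
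\[
\map(H,X)^{tC_p}\to\map(H',X^{tC_p})
\]
is an equivalence. Good triples are closed under finite colimits. A triple with $H$ induced and $H'=0$ is good. The Tate diagonal $N\to(N^{\otimes p})^{tC_p}$ of a finite spectrum $N$ is good as well: both sides are exact in $N$, by the proof of \cite[Proposition~III.1.1]{NS}, and for $N=\bS$ the map is the identity.

By construction \cite[\S III.2]{NS}, the triple $\varphi_p:H_j\to H_{pj}^{tC_p}$ is the realization of a simplicial triple, given in degree $q$ by
\[
(T^{\otimes(q+1)})_j\to\big((T^{\otimes p(q+1)})_{pj}\big)^{tC_p}.
\]
The summands on the right are indexed by sequences of weights. Those fixed by $C_p$ contribute finitely many Tate diagonals of finite spectra, and the others form an induced spectrum. So the triple is good in each degree. It is $pj$-skeletal, because edgewise subdivision does not raise dimension. Hence its realization is a finite colimit of good triples, which proves the claim.

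Finally, $L$ is coinduced along $C_m\subset\bT$ from the bounded below spectrum $Y=V^{\otimes m}\otimes X$. So $L^{h\bT}\to L^{t\bT}$ is the map $Y^{hC_m}\to Y^{tC_m}$, and $(L^{tC_p})^{h(\bT/C_p)}$ is the $p$-completion of $Y^{tC_m}$ by \cite[Lemma~II.4.2]{NS}. The spectrum $Y^{tC_m}$ is the limit of the $(\tau_{\le s}Y)^{tC_m}$ \cite[Lemma~I.2.6]{NS}, each of which is killed by a power of $m$. It is therefore the product of its $p$-completions for $p\mid m$. Thus the layer is $\Fib(Y^{hC_m}\to Y^{tC_m})\simeq Y_{hC_m}$.
\end{proof}

Let $\bS^n_\bullet$ be the degreewise suspension spectrum of the pointed simplicial set $\Delta^n/\partial\Delta^n$. Its terms are finite sums of copies of $\bS$, and its realization is $\bS^n=\Sigma^n\bS$.

\begin{cor}\label{cor:TR}
Let $X$ be a connective cyclotomic spectrum.
\begin{enumerate}
\item If $V$ is connective, so is $\TR(X;V)$.
\item The map $|\TR(X;\bS^n_\bullet)|\to\TR(X;\bS^n)$ is an equivalence.
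\item The map $\colim_n\Omega^n\TR(X;\bS^n)\to X$ induced by $\epsilon$ is an equivalence.
\end{enumerate}
\end{cor}
\begin{proof}
A tower which starts at zero and has $d$-connective layers has a $d$-connective limit, since its maps are surjective on $\pi_d$. This gives (1). It also shows that $\epsilon:\TR(X;\bS^n)\to\Sigma^nX$ has $2n$-connective fiber, which gives (3).

Claim (2) holds for each layer, hence for each $\TR^m$. The limit of the tower is the fiber of an endomorphism of $\prod_m\TR^m$. Realization commutes with products of simplicial connective spectra, because each homotopy group depends only on a fixed finite skeleton. This proves (2).
\end{proof}

\begin{constr}\label{constr:c}
For $\sC\in\perf$ put $\End(\sC;V)=\Fun_{\mathrm{ex}}(\Perf_{T_V},\sC)$. This is the $\infty$-category of twisted endomorphisms $(x,\,x\to V\otimes x)$. Let $\widetilde\K(\sC;V)$ be the reduced part of $V\mapsto\K^{\cn}(\End(\sC;V))$.

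As $\sU$ is symmetric monoidal, evaluation induces a natural map
\[
\K(\Fun_{\mathrm{ex}}(\sB,\sC))\to\map(\sU(\sB),\sU(\sC)).
\]
Applying $\THH$ and taking reduced parts, we get a map
\[
c:\widetilde\K(\sC;V)\to\TR(\THH(\sC);V),
\]
natural in $\sC$ and $V$. The composite $\epsilon c$ induces a natural map
\[
\theta:\colim_n\Omega^n\widetilde\K(\sC;\bS^n)\to\THH(\sC).
\]
\end{constr}

We use two known results. The first is the theorem of Dundas and McCarthy \cite{DM}, in the form proved by Harpaz, Nikolaus and Saunier. The second is due to Ramzi, who credits it independently to Efimov.

\begin{thm}[{\cite[Theorem~4.42]{HNS}, \cite[Theorem~A]{Ram25}}]\label{thm:DM}
As functors $\perf\to\Spt$, there is an equivalence $\colim_n\Omega^n\widetilde\K(-;\bS^n)\simeq\THH$. The endomorphism ring spectrum of this functor is $\bS[\bT]$.
\end{thm}

\begin{cor}\label{cor:theta}
The map $\theta$ is an equivalence.
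\end{cor}
\begin{proof}
By Theorem~\ref{thm:DM}, $\theta$ is an integer multiple of an equivalence. For $\sC=\Perf_\bS$ it sends the class $[(\bS,\id)]-[(\bS,0)]$ to $1\in\pi_0\THH(\bS)=\Z$. So the integer is $\pm1$.
\end{proof}

We now pass to additive categories. For $\sA\in\padd$, let $\End^\oplus(\sA;V)\subset\End(\sA^\fin;V)$ be the full additive subcategory of those pairs whose underlying object lies in $\sA$. Let $\widetilde\K{}^\oplus(\sA;V)$ be the reduced part of its connective K-theory. Writing $\sT_r=\Proj_{\bS\langle x_1,\dots,x_r\rangle}$, we have
\[
\End^\oplus(\sA;\bS^{\oplus r})\simeq\Fun_\times(\sT_r,\sA).
\]
This is the $\infty$-category of objects of $\sA$ with $r$ endomorphisms.

\begin{lem}\label{lem:additive}
For $n\ge1$, both of the following maps are equivalences:
\[
|\widetilde\K{}^\oplus(\sA;\bS^n_\bullet)|\to\widetilde\K{}^\oplus(\sA;\bS^n)\to\widetilde\K(\sA^\fin;\bS^n).
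\]
\end{lem}
\begin{proof}
We have $\End^\oplus(\sA;V)^\simeq\simeq\colim_{a\in\sA^\simeq}\Omega^\infty(V\otimes\map(a,a))$. The functor $\Omega^\infty$ preserves realizations of connective spectra \cite[Proposition~1.4.3.9]{HA}, and group completion preserves realizations. So the first map is an equivalence by \ref{ssec:plus}.

For the second map we show that $\End^\oplus(\sA;\bS^n)^\fin\to\End(\sA^\fin;\bS^n)$ is an equivalence. In the target, the mapping spectrum between pairs with underlying objects $a,b\in\sA$ is the fiber of a map $\map(a,b)\to\Sigma^n\map(a,b)$. It is connective, so the functor is fully faithful.

Let $(x,f)$ be a pair, where $x$ has weights in $[i,j]$. We show by induction on $j-i$ that it lies in the image. If $i=j$, it is a shift of an object of $\End^\oplus(\sA;\bS^n)$. Otherwise choose $y\to x$ with $y\in\Sigma^i\sA$ whose cofiber has weights in $[i+1,j]$. Since $\pi_0\map(y,\Sigma^nx)=0$, this lifts to a map $(y,0)\to(x,f)$. Its cofiber lies in the image by induction, hence so does $(x,f)$.
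\end{proof}

\begin{thm}\label{thm:recognition}
Let $\sA\in\padd$ and let $\tau:\THH(\sA)\to X$ be a map to a connective cyclotomic spectrum. Suppose that for all $r$ the map
\[
\tau_*c:\widetilde\K{}^\oplus(\sA;\bS^{\oplus r})\to\TR(X;\bS^{\oplus r})
\]
is bijective on $\pi_n$ for $n\ge0$. Then $\tau$ is an equivalence.
\end{thm}
\begin{proof}
By Corollary~\ref{cor:TR}(1) these maps are equivalences. Apply this to the terms of $\bS^n_\bullet$ and realize. By Lemma~\ref{lem:additive} and Corollary~\ref{cor:TR}(2), the map $\widetilde\K(\sA^\fin;\bS^n)\to\TR(X;\bS^n)$ is an equivalence for $n\ge1$. Together with Corollary~\ref{cor:TR}(3), this shows that the composite
\[
\colim_n\Omega^n\widetilde\K(\sA^\fin;\bS^n)\to\colim_n\Omega^n\TR(X;\bS^n)\xrightarrow{\ \epsilon\ }X
\]
is an equivalence. This composite is $\tau\theta$, so we conclude by Corollary~\ref{cor:theta}.
\end{proof}

\section{Cones and cylinders of additive categories}

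Next we develop enough homotopy theory of additive categories to attach cells without losing discreteness or flatness.

\begin{defn}
A class $\sP$ of connective $k$-modules is {\bf admissible} if it contains $k$ and is closed under extensions, retracts and filtered colimits. We write $\sX\subset\Cat_k$ for the full subcategory of those objects whose mapping spectra all lie in $\sP$, and $\sX_*$ for its pointed version. We write $\Alg_\sP\subset\sX_*$ for the $\infty$-category of $k$-algebras whose underlying module lies in $\sP$.
\end{defn}

\begin{exam}
The connective modules and the flat modules form admissible classes. If $k$ is discrete, so do the discrete modules, and then $\Alg_\sP=\Alg_k^\heartsuit$.
\end{exam}

We fix an admissible class $\sP$ from now on. By Lazard's theorem \cite[Theorem~7.2.2.15]{HA}, it is closed under tensoring with flat $\bS$-modules. These are the connective spectra $N$ for which $\Z\otimes N$ is a torsion-free abelian group in degree zero. We call $\sS\in\padd$ {\bf flat} if its mapping spectra are flat over $\bS$. Thus $\sX$ is closed under finite products, filtered colimits and tensoring with flat categories.

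\begin{defn}
A {\bf cofibration} is a fully faithful functor $\sA\to\sB$ in $\sX$ whose pushout along any map $\sA\to\sA'$ of $\sX$, formed in $\Cat_k$, lies in $\sX$.
\end{defn}

Cofibrations are closed under composition and pushout, and $0\to\sA$ is a cofibration for all $\sA\in\sX$.

\subsection{Cones}
Put $G=\bigoplus_\N\bS$ and let $\sF\subset\Spt$ be the additive $\infty$-category of retracts of $G$. For a set $O$ put $\sF^O=\prod_O\sF$. Every object of $\sF^O$ is a retract of the constant family $G_O$. Let $s_o\in\sF^O$ be the family which is $\bS$ at $o$ and zero elsewhere. These objects define a fully faithful functor $\bigoplus_O\Proj_\bS\to\sF^O$. Since $\sF^O$ has countable sums, the Eilenberg swindle gives $\sU(\sF^O)=0$.

\begin{lem}\label{lem:flat}
For $\sA\in\sX$ and any set $O$, the functor $\bigoplus_O\sA\to\sA\otimes\sF^O$ is a cofibration.
\end{lem}
\begin{proof}
Write $i:\sS\to\sE$ for this functor, which is fully faithful. Let $f=(f_o):\sS\to\sB$ be a map in $\sX$, with pushout
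\[
\sB\xrightarrow{\ j\ }\sD\xleftarrow{\ g\ }\sE.
\]
We show that $\sD\in\sX$. The case $f=\id$ then shows that $\sE\in\sX$. The category $\sD$ is generated by the objects $jb$ and $\bar a=g(a\otimes G_O)$, and $j$ is fully faithful. So there are three kinds of mapping spectra to consider.

Restriction identifies $\hat\sD$ with $\hat\sB\times_{\hat\sS}\hat\sE$. If $z\in\hat\sE$ satisfies $i^*z=0$, then the pair $(0,z)$ corepresents $\map(z,g^*(-))$, so it is $g_!z$. For $e\in\sE$ we apply this to $z=\Cofib(i_!i^*e\to e)$. We obtain a cofiber sequence
\begin{equation}\label{eq:cofiber}
j_!f_!i^*e\to g(e)\to(0,z)
\end{equation}
in $\hat\sD$. In particular $j^*g(e)\simeq f_!i^*e$.

For $e=a\otimes G_O$ we have $i^*e\simeq\bigoplus_o(a\otimes s_o)\otimes G$. With $G^\vee=\prod_\N\bS$, this gives the first of the equivalences
\[
\map(jb,\bar a)\simeq\bigoplus_o\map(b,f_oa)\otimes G,\qquad
\map(\bar a,jb)\simeq\bigoplus_o\map(f_oa,b)\otimes G^\vee.
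\]
The second follows from the same argument for the opposite categories, because $\map(G_O,s_o)\simeq G^\vee$. Evaluating \eqref{eq:cofiber} at $\bar a'$ gives a cofiber sequence of $k$-modules
\[
\bigoplus_o\map(\bar a',jf_oa)\otimes G\to\map(\bar a',\bar a)\to\map(a',a)\otimes C,
\]
where $C=\Cofib\big(\bigoplus_OG\otimes G^\vee\to\prod_O\map(G,G)\big)$.

It remains to see that the connective spectra $G^\vee$ and $C$ are flat. The spectrum $\Z$ has a cell structure with finite skeleta, so $\Z\otimes-$ commutes with products of connective spectra. Hence $\Z\otimes G^\vee\simeq\prod_\N\Z$. Likewise, $\Z\otimes C$ is the group of $O$-indexed families of column-finite integer matrices, modulo those families which have only finitely many nonzero rows in total. Both groups are torsion-free.
\end{proof}

\begin{constr}
For $f:\sA\to\sB$ in $\sX$ put
\[
\Cone(f)=\sB\sqcup_\sA(\sA\otimes\sF),\qquad \Cyl(f)=\Cone\big((\id,f):\sA\to\sA\times\sB\big).
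\]
By Lemmas~\ref{lem:flat} and~\ref{lem:pushout}, the functor $\sB\to\Cone(f)$ is a cofibration and $\sU(\Cone(f))\simeq\Cofib(\sU(f))$.

Let $\sI$ be the cylinder of the identity of $\Proj_\bS$. It is flat, by the case where $k=\bS$ and $\sP$ is the class of flat modules. The two factors give functors $\iota_+,\iota_-:\Proj_\bS\to\sI$. Both are motivic equivalences, and $\sU(\iota_-)\simeq-\sU(\iota_+)$. We put $\sI_m=\sI^{\otimes m}$ and write
\[
\iota=\id\otimes\iota_+^{\otimes m}:\sA\to\sA\otimes\sI_m.
\]

The inclusion of the first factor and the functoriality of $\Cyl$ give a factorization of $\iota f$ as
\begin{equation}\label{eq:factor}
\sA\to\Cyl(f)\to\Cyl(\id_\sB)\simeq\sB\otimes\sI.
\end{equation}
The first map is a cofibration. The second is a motivic equivalence, because the inclusion of the second factor $\sB$ into either cylinder is one.
\end{constr}

So we can factor $\iota f$, though not $f$ itself. This is enough to resolve finite diagrams.

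\begin{lem}\label{lem:resolution}
Let $Q$ be a finite poset and $A:Q\to\sX$ a diagram. There are an integer $m$, a diagram $A':Q\to\sX$ and an objectwise motivic equivalence $A'\to A\otimes\sI_m$ such that:
\begin{enumerate}
\item at each minimal element $q$, the map is $\iota:A_q\to A_q\otimes\sI_m$;
\item for downward closed subsets $Q_1\subset Q_2$, the functor $\colim_{Q_1}A'\to\colim_{Q_2}A'$ is a cofibration;
\item $\sU$ preserves the colimit of $A'$ over each downward closed subset.
\end{enumerate}
\end{lem}
\begin{proof}
We use induction on the size of $Q$. Let $q$ be maximal, and suppose that $A'\to A\otimes\sI_m$ is given on $Q\setminus\{q\}$. Put $\Lambda=\colim_{q'<q}A'_{q'}$. It lies in $\sX$ by (2), and it comes with a map $f:\Lambda\to A_q\otimes\sI_m$.

The nerve of $Q$ is obtained from that of $Q\setminus\{q\}$ by attaching a cone on $Q_{<q}$. So we can extend the composite $A'\to A\otimes\sI_m\to A\otimes\sI_{m+1}$ over $q$ by choosing any factorization $\Lambda\to A'_q\to A_q\otimes\sI_{m+1}$ of $\iota f$. If $q$ is minimal we use the one prescribed by (1). Otherwise we use \eqref{eq:factor}. In both cases the first map is a cofibration and the second is a motivic equivalence.

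If $Q_1$ is downward closed and contains $q$, then $\colim_{Q_1}A'$ is the pushout of $\Lambda\to A'_q$ along $\Lambda\to\colim_{Q_1\setminus\{q\}}A'$. So (2) and (3) follow from the inductive hypothesis and Lemma~\ref{lem:pushout}.
\end{proof}

The first use of these resolutions is to represent K-theory classes by functors.

\begin{prop}\label{prop:classes}
Let $\sE\in\padd$, $n\ge0$ and $\alpha:\Sigma^n\un\to\sU(\sE)$. There are a flat category $\sS$, a functor $h:\sS\to\sE\otimes\sI_m$ and a split epimorphism $q:\sU(\sS)\to\Sigma^n\un$ such that
\[
\sU(h)\simeq\sU(\iota)\circ\alpha\circ q.
\]
Moreover, $\sU(\sS)\simeq\Sigma^\infty_+Y\otimes\un$ for a finite complex $Y$.
\end{prop}
\begin{proof}
We first find a finite complex $Y$, two maps $e_\pm:Y\to\sE^\simeq$ and a split epimorphism $q:\Sigma^\infty_+Y\to\bS^n$ such that
\[
[e_+]-[e_-]\simeq\alpha q:\Sigma^\infty_+Y\to\K(\sE).
\]
For $n=0$ we take a point. For $n\ge1$ we may assume that $\sE=\Proj_R$. Let $Y_\infty\to S^n$ be the pullback along $\alpha$ of the acyclic map of \ref{ssec:plus}. It is acyclic, so $\Sigma^\infty_+Y_\infty\simeq\Sigma^\infty_+S^n$, and the projection of this spectrum to $\bS^n$ has a section. By compactness, the section factors through $\Sigma^\infty_+Y$ for some finite complex $Y$ over $Y_\infty$. The map $Y\to\BGL(R)$ factors through some $\BGL_r(R)\subset\sE^\simeq$. This is $e_+$, and $e_-$ is constant at $R^r$.

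Choose a finite poset $P$ with $|P|\simeq Y$. Apply Lemma~\ref{lem:resolution}, for flat categories over $\bS$, to the constant diagram $\Proj_\bS$ on $P$. We obtain $A'\to\sI_m$. The category $\sS=\colim_PA'$ is flat, and $\sU(\sS)\simeq\Sigma^\infty_+Y\otimes\un$.

The map $e_\pm:|P|\to\Map(\Proj_\bS,\sE)$ is a cocone on the constant diagram. Tensoring it with $\sI_m$ and restricting to $A'$ gives a functor $g_\pm:\sS\to\sE\otimes\sI_m$, with $\sU(g_\pm)\simeq\sU(\iota)\circ[e_\pm]$. Since $\sU(\iota_-)\simeq-\sU(\iota_+)$, the functor
\[
h=(g_+\otimes\iota_+)\oplus(g_-\otimes\iota_-):\sS\to\sE\otimes\sI_{m+1}
\]
has the required property.
\end{proof}

\section{Realization of cyclotomic spectra}\label{sec:realization}

In this section we prove the following lifting theorem.

\begin{thm}\label{thm:lift}
Let $\sA\in\sX$, let $X\in\Cyc_k$ be connective, and let $\tau:\THH(\sA)\to X$ be a map in $\Cyc_k$. Then there is a map $\sA\to\sA'$ in $\sX$ such that $\tau$ extends to an equivalence $\THH(\sA')\simeq X$. Moreover, one can arrange that the trace induces an equivalence $\Omega^\infty\K(\sA')\simeq\Omega^\infty\TC(X)$.
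\end{thm}

We will not control $\THH$ during the construction. Instead we control the K-theory of the categories $\Fun_\times(\sT_r,\sA)$, and apply Theorem~\ref{thm:recognition} at the end.

\begin{defn}
Let $Z\in\Mod_{\sU(k)}(\Mot)$. A {\bf category over} $Z$ is an object $\sA\in\sX$ with a $\sU(k)$-linear map $\tau:\sU(\sA)\to Z$. Evaluation and $\tau$ induce maps
\[
c_r:\K(\Fun_\times(\sT_r,\sA))\to\map_{\Mot}(\sU(\sT_r),\sU(\sA))\to\map_{\Mot}(\sU(\sT_r),Z).
\]
We call $\sA$ {\bf saturated} if $\pi_n(c_r)$ is bijective for all $n,r\ge0$.
\end{defn}

\begin{prop}\label{prop:saturate}
Every category $\sA$ over $Z$ admits a map over $Z$ to a saturated one $\sA'$. If $\K(\sA)$ and all $\K(k\langle x_1,\dots,x_r\rangle)$ are connective, one can arrange that $\K(\sA')$ is connective.
\end{prop}
\begin{proof}
Fix $r$ and $n$, and put $\sT=\sT_r$. This category is flat.

\emph{Creating a class.} Let $\beta:\Sigma^n\sU(\sT)\to Z$. Iterating $\Cone(-\to0)$ on $\Proj_\bS$ gives a flat category $\sS$ with $\sU(\sS)\simeq\Sigma^n\un$. Put
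\[
\sA_1=\sA\times(\Proj_k\otimes\sS\otimes\sT).
\]
Map $\sU(\sA_1)$ to $Z$ by $\tau$ and by the $\sU(k)$-linear extension of $\beta$. The tautological functor $\sS\to\Fun_\times(\sT,\sA_1)$ defines a class in $\K_n$ which $c_r$ sends to $\beta$.

\emph{Killing a class.} Put $\sE=\Fun_\times(\sT,\sA)$ and let $\alpha\in\K_n(\sE)$ satisfy $c_r(\alpha)=0$. Choose $h:\sS\to\sE\otimes\sI_m$ and $q$ as in Proposition~\ref{prop:classes}. Together with evaluation, $h$ gives a $k$-linear functor
\[
h':\Proj_k\otimes\sS\otimes\sT\to\sA\otimes\sI_m.
\]
Put $\sA_1=\Cone(h')\in\sX$. The map $\tau\circ\sU(\iota)^{-1}\circ\sU(h')$ is the $\sU(k)$-linear extension of $c_r(\alpha)\circ(q\otimes\id)$, which is null. So $\tau$ extends along $\sA\to\sA\otimes\sI_m\to\sA_1$.

The induced functor $\sE\to\Fun_\times(\sT,\sA_1)$ is a composite
\[
\sE\xrightarrow{\ \iota\ }\sE\otimes\sI_m\xrightarrow{\ u\ }\Fun_\times(\sT,\sA_1).
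\]
By the definition of the cone, $uh$ factors through $\sS\otimes\sF$. Hence $\sU(u\iota)\circ\alpha\circ q\simeq\sU(uh)\simeq0$. Since $q$ has a section, $\alpha$ maps to zero in $\K_n(\Fun_\times(\sT,\sA_1))$.

\emph{Iteration.} Categories over $Z$ admit filtered colimits, because $\sU$ preserves them. Well-order the set of all classes $\beta$ and $\alpha$ as above, for all $n$ and $r$. Treat them, or their images, one after another, taking colimits at limit ordinals. This gives $\sA\to\sA^{(1)}$. Repeat the process, and let $\sA'$ be the colimit of $\sA\to\sA^{(1)}\to\sA^{(2)}\to\cdots$. The functors $\K(\Fun_\times(\sT_r,-))$ preserve filtered colimits, so $\sA'$ is saturated.

In each step, the cofiber of $\K(\sA)\to\K(\sA_1)$ is the tensor product of $\K(k\langle x_1,\dots,x_r\rangle)$ with a connective finite spectrum. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
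The functor $\THH:\Mod_{\sU(k)}(\Mot)\to\Cyc_k$ preserves colimits, so it has a right adjoint $\rho$. The map $\tau$ makes $\sA$ a category over $\rho X$. Let $\sA\to\sA'$ be a map to a saturated one. By adjunction,
\[
\map_{\Mot}(\sU(\sT_r),\rho X)\simeq\map_{\Cyc}(\THH(\sT_r),X)\simeq\TC(X)\oplus\TR(X;\bS^{\oplus r}).
\]
Under this equivalence, $c_r$ is the sum of the map $c_0:\K(\sA')\to\TC(X)$ induced by the trace and, on connective covers, the map of Theorem~\ref{thm:recognition}. Both claims follow.
\end{proof}

To obtain rings we need a single generator which is preserved by all maps in a given diagram.

\begin{lem}\label{lem:rings}
Let $Q$ be a poset and $D:Q\to\sX_*$ a diagram. There are objectwise motivic equivalences
\[
D\leftarrow D'\to D''
\]
of diagrams in $\sX_*$ such that every $D''_q$ is an algebra, and $D'_q$ is an algebra whenever $D_q$ is.
\end{lem}
\begin{proof}
Choose a set $O(q)$ of representatives for the objects of $D_q$. Put
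\[
O_q=\coprod_{q'\le q}O(q'),\qquad O=\coprod_{q\in Q}O(q),\qquad
S_q=\bigoplus_{O_q}\Proj_k,\qquad \sG=\Proj_k\otimes\sF^O.
\]
The diagram $S$ is free, so the chosen objects define a map $f:S\to D$ of diagrams in $\Cat_k$. Similarly, the objects $s_o$ define a map from $S$ to the constant diagram $\sG$. Each $S_q\to\sG$ is a cofibration by Lemma~\ref{lem:flat}, since $\sF^O=\sF^{O_q}\times\sF^{O\setminus O_q}$. Put
\[
D'=D\times\sG,\qquad D''=(D\times S)\sqcup_S\sG,
\]
where the pushout is taken along $(f,\id)$. We point $D'$ by the base point of $D$ together with $G_O$. We point $D''$ so that the map $D'\to D''$, which is the sum of the maps from $D$ and from $\sG$, is pointed.

Since $\sU(\sG)=0$, the projection $D'\to D$ is a motivic equivalence. By Lemma~\ref{lem:pushout}, so is $D'\to D''$. The claim about $D'_q$ holds because $G_O$ generates $\sG$. In $D''_q$, the object $s_o$ for $o\in O_q$ is the sum of the $o$th generator of $S_q$ and its image in $D_q$. So all objects of $D_q$ and all generators of $S_q$ become retracts of $G_O$, which is a retract of the base point. Thus $D''_q$ is an algebra.
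\end{proof}

\begin{cor}
Every connective $X\in\Cyc_k$ is equivalent to $\THH(R)$ for a flat $k$-algebra $R$.
\end{cor}
\begin{proof}
Let $\sP$ be the class of flat modules. Apply Theorem~\ref{thm:lift} to $\sA=0$, point $\sA'$ by any object, and apply Lemma~\ref{lem:rings}.
\end{proof}

\section{The localization of the category of rings}

We have $\HH(R/k)\simeq\THH(R)\otimes_{\THH(k)}k$. The map $\THH(k)\to k$ is bijective on $\pi_0$, so base change along it is conservative on connective modules. Hence a map of connective $k$-algebras lies in the class $W$ of $\HH(-/k)$-equivalences if and only if it is inverted by $\THH$.

\begin{thm}\label{thm:main}
For every admissible class $\sP$, the functor $\THH$ induces an equivalence
\[
\Alg_\sP[W^{-1}]\simeq\Cyc^{\cn}_{k,*}.
\]
\end{thm}

We use the following standard criterion; compare \cite[Lemma~1.3.6]{Hin}.

\begin{lem}\label{lem:criterion}
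Let $F:\sC\to\sD$ be a functor. Suppose that for each $n$, all fibers of $\Fun([n],\sC)\to\Fun([n],\sD)$ are weakly contractible. Then $F$ is the localization at the class of maps which it inverts.
\end{lem}
\begin{proof}
Let $\Fun([n],\sC)^w$ be the wide subcategory of transformations inverted by $F$. By \cite[Theorem~3.8]{MG}, the localization is the $\infty$-category associated with the simplicial space $[n]\mapsto|\Fun([n],\sC)^w|$. For a functor to an $\infty$-groupoid, taking fibers commutes with taking classifying spaces. So the hypothesis identifies this simplicial space with $[n]\mapsto\Fun([n],\sD)^\simeq$, the complete Segal space of $\sD$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a diagram $X_0\to\dots\to X_n$ in $\Cyc^{\cn}_{k,*}$. We view it as a diagram $X:[n]^\triangleleft\to\Cyc_k$ with value $X_{-1}=\THH(k)$ at the cone point. Let $\Phi$ and $\Phi^+$ be the fibers over $X$ of $\Fun([n],\Alg_\sP)$ and $\Fun([n],\sX_*)$. Thus $\Phi$ is a full subcategory of $\Phi^+$.

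By Lemma~\ref{lem:criterion} we must show that $\Phi$ is weakly contractible. By simplicial approximation, every map from a sphere to $|\Phi|$ is represented on an iterated subdivision of the boundary of a simplex, which is the nerve of a finite poset. So it suffices to show that each functor $R:P\to\Phi$ from a finite poset factors up to homotopy through a contractible space. The case $P=\varnothing$ will show that $\Phi$ is nonempty.

\emph{Step 1: resolving the diagram.} Put $Q=(P\times[n])^\triangleleft$ and let $\pi:Q\to[n]^\triangleleft$ be the projection. The functor $R$ is a diagram $A:Q\to\sX$ with value $\Proj_k$ at the cone point, together with an equivalence $\THH(A)\simeq\pi^*X$ which is the identity there. Lemma~\ref{lem:resolution} gives objectwise motivic equivalences
\[
A\to A\otimes\sI_m\leftarrow A'
\]
which agree at the cone point. We point $A\otimes\sI_m$ by $\iota$ and transport the identification with $\pi^*X$. Then these maps are natural transformations of functors $P\to\Phi^+$.

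\emph{Step 2: constructing a cocone.} Let $B:[n]^\triangleleft\to\Cat_k$ be the left Kan extension of $A'$ along $\pi$. So $B_{-1}=\Proj_k$, and $B_i$ is the colimit of $A'$ over $(P\times[i])^\triangleleft$. By Lemma~\ref{lem:resolution}, each $B_{i-1}\to B_i$ is a cofibration, and $\THH$ preserves this Kan extension. We therefore get a map $\THH(B)\to X$.

We construct a map $B\to B'$ of diagrams in $\sX$ over which this extends to an equivalence $\THH(B')\simeq X$. Put $B'_{-1}=\Proj_k$. Given $B'_{i-1}$, the pushout $B'_{i-1}\sqcup_{B_{i-1}}B_i$ lies in $\sX$ and is preserved by $\THH$. So its $\THH$ maps to $X_i$, and Theorem~\ref{thm:lift} provides $B'_i$. As $[n]^\triangleleft$ is freely generated by its successive edges, these choices assemble to the required diagram.

The composite $A'\to\pi^*B\to\pi^*B'$ is a natural transformation from $A':P\to\Phi^+$ to a constant functor.

\emph{Step 3: returning to algebras.} Let $P'$ be the poset obtained from $P\times\{0<1>2\}$ by adjoining an element which lies above exactly $P\times\{2\}$. Its nerve is a cylinder on $P$ with a cone attached at one end, so it is contractible. Steps 1 and 2 extend $R$ from $P=P\times\{0\}$ to a functor $D:P'\to\Phi^+$.

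Apply Lemma~\ref{lem:rings} to the corresponding diagram $P'\times[n]\to\sX_*$. We get a functor $D'':P'\to\Phi$ and natural transformations
\[
R\leftarrow D'|_P\to D''|_P
\]
of functors $P\to\Phi$. So $|R|$ factors up to homotopy through $|P'|$.
\end{proof}

\section{Applications to the cyclotomic trace}

\begin{thm}\label{thm:universal}
In $\Alg_\sP[W^{-1}]$ there are natural equivalences
\[
\Map(k\times k,R)\simeq\Omega^\infty\TC(R),\qquad \Map(k[x],R)\simeq\Omega^\infty\TR(R).
\]
Moreover, each of the natural transformations
\begin{gather*}
\Map_{\Alg_\sP}(k\times k,R)\to\Omega^\infty\TC(R),\qquad \Omega^\infty R\to\Omega^\infty\TR(R),\\
\Omega^\infty\K(R)\xrightarrow{\mathrm{tr}}\Omega^\infty\TC(R)
\end{gather*}
on $\Alg_\sP$ is initial among transformations from its source to a space-valued functor which inverts $W$.
\end{thm}
\begin{proof}
The pointed module $\THH(k\times k)$ is the sum of its base point and one copy of $\THH(k)$. The pointed module $\THH(k[x])$ is the sum of its base point and the free $\THH(k)$-module on the positive weight part of $\THH(\bS[x])$. So the two equivalences follow from Theorem~\ref{thm:main}.

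By the same theorem, the functors which invert $W$ form a full subcategory equivalent to the functors on $\Cyc^{\cn}_{k,*}$. So the initial transformation to such a functor is the unit of left Kan extension along $\THH$. Left Kan extension preserves corepresentable functors, which handles the first two transformations.

For the third, fix $X\in\Cyc^{\cn}_{k,*}$. The value at $X$ of the Kan extension of $\Omega^\infty\K$ is the classifying space of the $\infty$-category of triples
\[
\big(R,\ \tau:\THH(R)\to X,\ \kappa\in\Omega^\infty\K(R)\big).
\]
This $\infty$-category maps to $\Omega^\infty\TC(X)$ by $\tau_*\mathrm{tr}(\kappa)$. We must show that the fiber $\Psi$ over any point $t$ is weakly contractible.

Given a finite poset $P$ and a functor $P\to\Psi$, forget the points $\kappa$ and perform the three steps of the previous proof with $n=0$. They apply unchanged when $\THH(A)\to\pi^*X$ is just a map. In Step 2 we use the last sentence of Theorem~\ref{thm:lift}, so that the fiber of $\Omega^\infty\K(B'_0)\to\Omega^\infty\TC(X)$ over $t$ is contractible. The transformations in Steps 1 and 3 are motivic equivalences, so the points $\kappa$ can be transported along them in either direction. They extend over the cone point because that fiber is contractible. So $|P|\to|\Psi|$ factors up to homotopy through the contractible space $|P'|$.
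\end{proof}

\begin{thm}\label{thm:trace}
Let $k$ be a regular noetherian commutative ring. Let $X\in\Cyc_k$ and $M\in\Mod_{\K(k)}$ be connective, and let $f:M\to\TC(X)$ be $\K(k)$-linear. There are a flat $k$-algebra $R$ and equivalences $\K(R)\simeq M$ and $\THH(R)\simeq X$ which identify the cyclotomic trace of $R$ with $f$.
\end{thm}
\begin{proof}
Let $\rho$ be as in the proof of Theorem~\ref{thm:lift}, so that $\K(\rho X)\simeq\TC(X)$. The functor $\K:\Mod_{\sU(k)}(\Mot)\to\Mod_{\K(k)}$ preserves colimits, so it has a right adjoint $\sigma$. The counit is an equivalence, since $\K(\sigma N)\simeq\map_{\K(k)}(\K(k),N)\simeq N$. Put
\[
Z=\rho X\times_{\sigma\TC(X)}\sigma M.
\]
Applying $\K$ to the projection $Z\to\rho X$ gives $f$.

By a theorem of Gersten \cite{Ger}, the map $\K(k)\to\K(k\langle x_1,\dots,x_r\rangle)$ is an equivalence for regular noetherian $k$. In negative degrees this follows by applying his theorem to Laurent polynomial rings over $k$. These spectra are connective. Let $N_r$ be the complement of $\un$ in $\sU(\sT_r)$. Then $\K(\sU(k)\otimes N_r)=0$, so $\map_{\Mot}(N_r,\sigma(-))=0$. Hence
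\[
\map_{\Mot}(N_r,Z)\simeq\map_{\Mot}(N_r,\rho X)\simeq\TR(X;\bS^{\oplus r}).
\]

Let $\sP$ be the class of flat modules. Proposition~\ref{prop:saturate}, applied to $\sA=0$, gives a saturated category $\sA'$ over $Z$ with connective K-theory. Saturation for $r=0$ shows that $\K(\sA')\to\K(Z)\simeq M$ is an equivalence. Saturation for all $r$ and Theorem~\ref{thm:recognition} show that $\sU(\sA')\to Z\to\rho X$ is adjoint to an equivalence $\THH(\sA')\simeq X$. This composite is therefore the unit of the adjunction, which induces the cyclotomic trace on $\K$. So the trace of $\sA'$ is $f$. Finally, Lemma~\ref{lem:rings} replaces $\sA'$ by a flat $k$-algebra with the same motive.
\end{proof}

\begin{exam}
Let $(A_n)_{n\ge0}$ and $(B_n)_{n\ge0}$ be sequences of abelian groups. Make $\bigoplus_n\Sigma^nA_n$ a $\K(\Z)$-module through $\K(\Z)\to\Z$. Make $\bigoplus_n\Sigma^nB_n$ a cyclotomic $\THH(\Z)$-module through $\THH(\Z)\to\Z$, with trivial circle action and zero Frobenius maps. Taking $f=0$, we obtain a torsion-free ring $R$ with $\K_n(R)\cong A_n$ and $\THH_n(R)\cong B_n$ for all $n\ge0$.
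\end{exam}

\begin{rem}
Theorem~\ref{thm:trace} fails for $k=\Q[\varepsilon]/\varepsilon^2$. If $R$ is a flat $k$-algebra with $\THH(R)=0$, then $\THH(R/\varepsilon)=0$ by base change. So $\K(R)\simeq\K(R/\varepsilon)$ by the Dundas--Goodwillie--McCarthy theorem \cite{DGM}, and the nonzero class $1+\varepsilon\in\K_1(k)$ acts by zero on $\K_*(R)$. Thus the pair $M=\K^{\cn}(k)$, $X=0$ is not realized.
\end{rem}

\end{document}
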